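\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\dfn}[1]{{\em #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator\tb{tb}
\DeclareMathOperator\sg{sg}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\begin{document}

\title{On Legendrian links and genus one open books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Legendrian link in a closed contact $3$-manifold is a union of disjoint non-separating curves on a single page of a genus one open book supporting the contact structure. In particular, the support genus of a Legendrian knot is always zero or one, and Legendrian surgery on an arbitrary link amounts to composing a genus one monodromy with a positive multi-twist.
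\end{abstract}

\maketitle

\section{Introduction}
In this paper we give a normal form for Legendrian links, and hence for contact surgeries: every Legendrian link is a collection of parallel curves on a punctured torus.

There are two basic questions about describing contact manifolds by surgery. The first is when two descriptions give the same manifold. Etnyre and Shah \cite{EtnyreShah} conjectured that contact surgeries with different slopes on a non-trivial Legendrian knot in $(S^3,\xi_{std})$ are never contactomorphic, and proved this outside a small family of Lagrangian slice knots; see also \cite{CDS}. Their conjecture follows from the smooth cosmetic surgery conjecture, a proof of which has now been announced \cite{OpenAI}. The second question, which is the one we address, is how complicated a contact surgery has to be.

Open books provide a natural measure. By work of Giroux \cite{Giroux02}, a Legendrian link $\Lambda$ in a closed contact $3$-manifold $(Y,\xi)$ lies on a page of some open book supporting $\xi$, and contact $(\pm1)$-surgery on $\Lambda$ changes the monodromy by Dehn twists along its components. Following Onaran \cite{Onaran10}, the \dfn{support genus} $\sg(\Lambda)$ is the least genus of such a page. For the empty link this is the support genus $\sg(\xi)$ of Etnyre and Ozbagci \cite{EtnyreOzbagci}.

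Onaran showed that null-homologous loose knots have support genus zero and that some Legendrian knots have positive support genus \cite{Onaran10}; see also \cite{Onaran20}. Li and Wang \cite{LiWang} computed the invariant for the right-handed trefoils and some other knots. The general constructions, such as the one in \cite{AkbulutOzbagci}, use pages whose genus grows with the complexity of the link. This leaves the following question, which is already of interest for knots in $(S^3,\xi_{std})$.

\begin{question}
Is there a bound on the support genus of a Legendrian link that is independent of the link and of the ambient contact manifold?
\end{question}

Our main result gives the best possible answer.

\begin{theorem}\label{main}
Let $\Lambda$ be a Legendrian link in a closed, connected contact $3$-manifold $(Y,\xi)$. Then $\xi$ is supported by an open book of genus one such that $\Lambda$ lies on a single page, the page framing is the contact framing, and each component of $\Lambda$ is non-separating in the page.
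\end{theorem}

No hypothesis is made on $\xi$, on the homology classes of the components, or on their classical invariants, and the link is not stabilized. Disjoint non-separating curves on a torus are isotopic, so the components of $\Lambda$ become parallel when the boundary of the page is capped off. The theorem characterizes Legendrian surgery as follows, where $\tau_\gamma$ is the right-handed Dehn twist about $\gamma$.

\begin{corollary}\label{surgerycor}
A contact manifold $(Y_+,\xi_+)$ is obtained from $(Y_-,\xi_-)$ by Legendrian surgery on an $l$-component link if and only if they are supported by open books $(P,\psi\,\tau_{\gamma_1}\cdots\tau_{\gamma_l})$ and $(P,\psi)$, respectively, where $P$ has genus one and $\gamma_1,\ldots,\gamma_l$ are disjoint non-separating curves.
\end{corollary}

It also determines the support genus of many knots, among them all positive torus knots with maximal Thurston-Bennequin invariant.

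\begin{corollary}\label{knotcor}
Every Legendrian knot has support genus zero or one. Every Legendrian knot $L$ in $(S^3,\xi_{std})$ with $\tb(L)>0$ has support genus exactly one.
\end{corollary}

\begin{remark}
For the empty link, Theorem~\ref{main} says that $\sg(\xi)\leq 1$, a possibility raised in \cite{Etnyre04} and \cite[Problem~3.45]{K3}. Orbegozo Rodriguez and Stenhede \cite{OrbegozoStenhede} showed that this bound is preserved by connected sums, and Stenhede \cite{Stenhede} proved it for a class of Seifert fibered spaces. Bounding the support genus of a contact manifold and of all its surgeries does not by itself put the surgery link on a page, since the open books obtained need not be related.
\end{remark}

The proof starts from a high genus open book containing $\Lambda$. We write its monodromy as a large power of the boundary twist followed by left-handed twists about a fixed set of curves. An explicit deformation of contact forms then exhibits $(Y,\xi)$ as inadmissible transverse surgery on a link $T$ in the unit tangent bundle of a closed surface, with $\Lambda$ a union of conormal circles. The unit tangent bundle has a genus one open book, and we arrange two things at once: each component of $T$ meets each page exactly once, and $\Lambda$ lies on a page. Surgery on such a link $T$ only punctures the page.

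\begin{remark}
The genus one open book on the unit tangent bundle is not new. It goes back to the surfaces of section of Birkhoff \cite{Birkhoff} and Fried \cite{Fried}, and was studied in contact geometry by Massot \cite{Massot}, Ozbagci \cite{Ozbagci}, and Dehornoy and Ozbagci \cite{DehornoyOzbagci}. Our formula for it is a variant of A'Campo's \cite{ACampo}. Stenhede \cite{Stenhede} showed that powers of the boundary twist give contact surgeries on fibers of this bundle. We prove a version of that fact by a different method, because we must keep track of $T$ and $\Lambda$. We also rely on Conway's comparison of transverse and contact surgery \cite{Conway}.
\end{remark}

Section~\ref{background} collects the background. The open book on the unit tangent bundle is studied in Section~\ref{unit}, and the results above are proven in Section~\ref{proofs}. One computation is deferred to Appendix~\ref{comp}.

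\section{Background and preliminary results}\label{background}

All $3$-manifolds are closed, connected and oriented, and contact structures are positive and cooriented. We refer to \cite{Etnyre06} for open books and to \cite{Honda00} for tight contact structures on solid tori. A \dfn{contact $(n)$-surgery} replaces a standard neighborhood of a Legendrian knot by a tight solid torus whose meridian has slope $n$ with respect to the contact framing.

\subsection{Adapted forms}
Let $(B,\pi)$ be an open book on $Y$, so that $\pi\colon Y\setminus B\to\R/2\pi\Z$ is a fibration that is the angular coordinate on a neighborhood $B\times D^2$. We call a $1$-form $\alpha$ \dfn{adapted} if it is positive on $B$ and $d\alpha$ is positive on the interiors of the pages. The open book supports the kernel of any adapted contact form. We say that a Legendrian link \dfn{lies on a page} if it is contained in a page and the contact structure is defined by an adapted form. The Reeb field is then transverse to both the page and the contact planes, so the two framings agree.

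We need a relative version of Giroux's uniqueness argument.

\begin{lemma}\label{adapted}
Let $\alpha_0$ and $\alpha_1$ be adapted to $(B,\pi)$.
\begin{enumerate}
\item There is a function $\varrho\geq0$, constant outside an arbitrarily small neighborhood of $B$, such that $\alpha_0+K\varrho\,d\pi$ is an adapted contact form for all large $K$.
\item Suppose that $\alpha_0$ and $\alpha_1$ are contact forms. Let $T$ and $\Lambda$ be disjoint links in $Y\setminus B$. Assume that $\alpha_0,\alpha_1>0$ and $d\pi\geq0$ on $T$, and that $\Lambda$ is contained in a page and is Legendrian for both forms. Then there is a contactomorphism $(Y,\ker\alpha_0)\to(Y,\ker\alpha_1)$ preserving each component of $T$ and of $\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $B\times D^2$ so small that $\alpha_j\wedge r\,dr\wedge d\pi>0$ on it for $j=0,1$. Let $\varrho$ be a non-decreasing function of $r$ that equals $r^2$ near $B$ and is constant outside this neighborhood. For any convex combination $\alpha$ of $\alpha_0$ and $\alpha_1$, the form $\alpha_K=\alpha+K\varrho\,d\pi$ is adapted and
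\[
\alpha_K\wedge d\alpha_K=\alpha\wedge d\alpha+K(\varrho\,d\pi\wedge d\alpha+\alpha\wedge d\varrho\wedge d\pi).
\]
Both terms in parentheses are non-negative. The first is positive off $B$ and the second is positive on $B$. This gives Item~(1).

For Item~(2), increase $K$ from $0$, interpolate linearly, and decrease $K$ again. This is a path of contact forms for which $T$ is transverse and $\Lambda$ is Legendrian. Now apply Gray's theorem and the contact isotopy extension theorem.
\end{proof}

\begin{theorem}[Giroux \cite{Giroux02}; see {\cite[Section~4]{Etnyre06}}]\label{giroux}
Every Legendrian link lies on a page of a supporting open book. After positive stabilizations, one may assume that the binding is connected and that the genus is any sufficiently large integer.
\end{theorem}

When the binding is connected, the complement of the link in the page is connected. Indeed, by Stokes' theorem no union of Legendrian curves bounds a subsurface of the page.

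\subsection{Dehn twists and contact surgery}\label{twists}
Contact $(\pm1)$-surgery on a Legendrian curve $c$ on a page composes the monodromy with $\tau_c^{\mp1}$, see \cite{Gay} and \cite[Theorem~5.7]{Etnyre06}. We will use that this operation is local, so we recall the model.

Suppose the adapted form is $K\,d\pi+y\,dx$ near $c=\{y=0,\ \pi=0\}$, where $x\in\R/\Z$. Choose a function $q(y)$ with $q'$ even, supported near $0$, and of integral $\pm1$. Let $H$ be the compactly supported function with $H'=yq'$. The map
\[
(x,y,\pi)\mapsto(x+q(y),\,y,\,\pi-H(y)/K)
\]
preserves the form. Cutting along $\{\pi=0\}$ near $c$ and regluing by this map inserts a Dehn twist in the monodromy. It also replaces a standard neighborhood of $c$ by another solid torus of the same kind, so it is a contact $(\pm1)$-surgery. The form remains adapted and is unchanged away from $c$.

\subsection{Transverse surgery}
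A transverse knot has a neighborhood foliated by tori with linear characteristic foliations, whose slopes approach the meridian as the tori shrink to the knot. \dfn{Inadmissible surgery} continues this rotation past the meridian until it first reaches a prescribed slope, and then collapses the leaves on that torus \cite{BaldwinEtnyre, Conway}. The result depends only on the slope and the transverse isotopy class. The surgery is \dfn{integral} if the slope is a longitude.

For an integer $n\geq 2$ there are two contact $(n)$-surgeries on a Legendrian knot, and for $n=1$ there is one. They are described as follows.

\begin{theorem}[Conway \cite{Conway}]\label{conway}
Let $n\geq1$ be an integer. Any contact $(n)$-surgery on a Legendrian knot $L$ is an integral inadmissible surgery on the positive transverse push-off of $L$ for one of the two orientations of $L$. The identification is the identity outside a standard neighborhood of $L$. When $n=1$, either orientation may be used.
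\end{theorem}

We call a transverse link $T\subset Y\setminus B$ a \dfn{pure braid} if $d\pi>0$ along $T$ and each component meets each page once. The next lemma reverses the operation of capping off a binding component; compare \cite{BaldwinEtnyre}.

\begin{lemma}\label{braid}
Let $\alpha$ be a contact form adapted to $(B,\pi)$, let $\Lambda$ be a Legendrian link on a page, and let $T$ be a pure braid disjoint from $\Lambda$. Then any integral inadmissible surgery on $T$ is supported by an open book whose page is the old page with one small disk removed for each component of $T$. The link $\Lambda$ lies on this page as the same collection of curves.
\end{lemma}
\begin{proof}
Near a component of $T$ choose coordinates $(r,\varphi,\theta)$ on $D^2\times S^1$ with $\theta=\pi$ and $T=\{r=0\}$, so that the $\theta$-circles have the surgery slope. By the parametric Darboux theorem we may assume that $d\alpha$ restricts to $2r\,dr\wedge d\varphi$ on each disk. Thus $\alpha=r^2d\varphi+du+u_1\,d\theta$ for some functions $u$ and $u_1$.

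Let $\chi$ be a cutoff function equal to $1$ near $T$. The form
\[
\alpha-d(\chi u)+\chi(1-u_1)\,d\theta
\]
is adapted, and it equals $d\theta+r^2d\varphi$ near $T$. By Lemma~\ref{adapted} we may therefore assume that $\alpha=K\,d\theta+r^2d\varphi$ for $r\leq r_0$, with $K$ large and $\Lambda$ still Legendrian.

Replace $\{r\leq r_0\}$ by a solid torus with radial coordinate $s\in[0,r_0]$ in which the $\theta$-circles collapse at $s=0$. Give it the form $A(s)\,d\theta+C(s)\,d\varphi$, where $(A,C)=(K,s^2)$ near $s=r_0$ and $(A,C)=(s^2,s^2-1)$ near $s=0$. We may arrange that $C'>0$ and $A'\geq0$ for $s>0$, and that $A'=0$ wherever $C\geq0$. Then $AC'-A'C>0$ for $s>0$, so this is a contact form.

As $s$ decreases, the characteristic foliation passes through the old meridian once, at $C=0$, and stops when it first reaches the surgery slope. So this is the inadmissible surgery. The fibration $\theta$ extends with the new core as a binding component, oriented by $-\varphi$. The form is positive on this core, and $C'>0$ says that its differential is positive on the pages.
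\end{proof}

\subsection{Factoring monodromies}\label{factoring}
Let $\Sigma$ be a surface of genus $g\geq3$ with one boundary component $\partial$. Let $c_1,\ldots,c_{2g}$ be a chain of curves, and let $a$ and $a'$ be the boundary components of a regular neighborhood of $c_1\cup c_2\cup c_3$. Put $\CC=\{a,a',c_1,\ldots,c_{2g}\}$.

\begin{lemma}\label{factor}
Let $\psi$ be a mapping class of $\Sigma$. For all sufficiently large $k$, we can write $\psi$ as the product of $\tau_\partial^k$ and left-handed Dehn twists about curves in $\CC$.
\end{lemma}
\begin{proof}
The twists about $a,c_1,\ldots,c_{2g}$ are Humphries' generators of the mapping class group, and they satisfy the chain relations
\[
(\tau_{c_1}\cdots\tau_{c_{2g}})^{4g+2}=\tau_\partial\quad\text{and}\quad(\tau_{c_1}\tau_{c_2}\tau_{c_3})^4=\tau_a\tau_{a'},
\]
see \cite[Chapters~4 and~5]{FarbMargalit}. Consider the monoid generated by $\tau_\partial$ and the $\tau_c^{-1}$ for $c\in\CC$. By the first relation it contains each $\tau_{c_j}$, and then by the second it contains $\tau_a$. So it is the whole group. Finally, $\tau_\partial$ is central and $\tau_\partial^{-1}$ is a product of the $\tau_{c_j}^{-1}$, so the exponent of $\tau_\partial$ can be increased at will.
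\end{proof}

\section{Braids and Legendrian curves in a unit tangent bundle}\label{unit}

Throughout this section $g\geq3$ is odd, $m=(g+1)/2$, and $n=4m=2g+2$.

\subsection{The surface}
Consider the $n$-gon
\[
Q=\{z\in\C : |\re z^m|\leq1,\ |\im z^m|\leq1\},
\]
and write $z^m=x+iy$. Number its sides $s_1,\ldots,s_n$ clockwise, so that $s_j$ lies over $x=1$, $y=-1$, $x=-1$ or $y=1$ according as $j\equiv1,2,3$ or $0\pmod4$. Take four copies $Q_{00},Q_{01},Q_{10},Q_{11}$ of $Q$. Glue copies that differ only in the first index along their odd sides, and copies that differ only in the second index along their even sides, always by the identity. The result is a closed surface $S$ with $\chi(S)=4-n$, so $S$ has genus $g$.

We call the four copies \dfn{faces}. The faces $Q_{00}$ and $Q_{11}$ are \dfn{positive} and the other two are \dfn{negative}. The copies of $s_j$ form a simple closed curve $c_j$. It meets each of $c_{j-1}$ and $c_{j+1}$ in a single \dfn{vertex}, with indices taken modulo $n$, and is disjoint from the others.

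Using the reflections $x\mapsto2-x$ and $y\mapsto2-y$, the map $(x,y)$ on $Q_{00}$ extends to a covering $S\to\R^2/4\Z^2$ branched at the four centers of the faces. We orient $S$ by $dx\wedge dy$. The involution $\iota$ that exchanges $Q_{00}$ with $Q_{11}$ and $Q_{01}$ with $Q_{10}$ covers $(x,y)\mapsto(2-x,2-y)$.

In each face let $r$ be the distance to the center in the flat metric $dx^2+dy^2$. In terms of $\varphi=\arg z$, this metric is $dr^2+m^2r^2d\varphi^2$. We smooth it to $dr^2+\kappa(r)^2d\varphi^2$, where $\kappa'>0$, $\kappa=r$ near $0$, and $\kappa=mr$ for $r\geq1/16$. The Hessian of $r^2/2$ is then $dr^2+r\kappa\kappa'\,d\varphi^2$, which is positive definite.

Let $V$ be the unit tangent bundle of $S$, identified with the unit cotangent bundle. Its canonical contact form $\alpha_V$ takes the value $\langle v,\gamma'\rangle$ on the velocity of a path $(\gamma,v)$, and its Reeb flow is the geodesic flow. Over the flat region we write $v=(v_x,v_y)$.

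\subsection{The open book}
Choose a smooth even function $f\colon\R/4\Z\to\R$ with $f(x+2)=-f(x)$ and the following properties. It is positive on $(-1,1)$, equals $e^{-x^2/2}$ for $|x|\leq1/2$, is linear near its simple zero at $x=1$, and $\ell=-f'/f$ has positive derivative on $(-1,1)$. Then $f'^2-ff''>0$ everywhere. For small $\delta>0$ set
\[
F=F_1F_2,\qquad F_1=f(x)-i\delta f'(x)v_x,\qquad F_2=f(y)-i\delta f'(y)v_y,
\]
away from the centers. The zero set $B$ of $F$ consists of the $2n$ tangent lifts of the curves $c_j$, each taken in both directions.

Over the interior of a face let $W$ be the derivative in the direction $v$ of $-\log|f(x)f(y)|$. So $W=\ell(x)v_x+\ell(y)v_y$ in the flat region, and $W$ is the derivative of $r^2/2$ where $r\leq1/2$. Over the interior of a face we have
\[
\arg F=\Theta_0+\arctan(\delta\ell(x)v_x)+\arctan(\delta\ell(y)v_y),
\]
where $\Theta_0=0$ for a positive face and $\Theta_0=\pi$ for a negative one. For $1/4\leq r\leq1/2$ this differs from $\Theta_0+\delta W$ by $O(\delta^3)$ in the $C^1$ norm.

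Define $\Theta\colon V\setminus B\to\R/2\pi\Z$ to be $\arg F$ for $r\geq1/2$ and $\Theta_0+\delta W$ for $r\leq1/4$, interpolating by a cutoff function of $r$. Over the interior of a face, $\Theta-\Theta_0$ lies in $(-\pi,\pi)$ and has the same sign as $W$.

Let $(\gamma,v)$ be a path in $V\setminus B$ over the flat region, with $\gamma=(x,y)$ a unit speed straight line and $v$ constant. Then
\begin{equation}\label{rate}
(\arg F)'=\delta\,v_xx'\,\frac{(f'^2-ff'')(x)}{|F_1|^2}+\delta\,v_yy'\,\frac{(f'^2-ff'')(y)}{|F_2|^2},
\end{equation}
while for $r\leq1/2$ we have $\Theta'=\delta\langle v,\gamma'\rangle+O(\delta^3)$. So for small $\delta$,
\begin{equation}\label{mono}
\Theta'>0\quad\text{whenever}\quad v_xx'\geq0,\quad v_yy'\geq0,\quad\text{and}\quad\langle v,\gamma'\rangle\geq1/2 .
\end{equation}

\begin{lemma}\label{openbook}
For small $\delta$, the pair $(B,\Theta)$ is a genus one open book to which $\alpha_V$ is adapted.
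\end{lemma}
\begin{proof}
The function $\Theta$ increases along the geodesic flow. This follows from \eqref{mono} in the flat region and from the convexity of $r^2/2$ near the centers.

Along a component of $B$ on which $F_1=0$, we have $F_2\neq0$ and $d\alpha_V=dv_x\wedge dx$. Hence
\[
d\re F_1\wedge d\im F_1=\delta f'(x)^2\,d\alpha_V
\]
there, and the same holds with the two factors exchanged. So $F$ gives normal coordinates along $B$, and $\alpha_V$ is positive on $B$ oriented as the boundary of the pages. Thus $(B,\Theta)$ is an open book and $\alpha_V$ is adapted.

Consider the open page $\{\Theta=0\}$. Over the interior of a positive face it is the set $\{W=0\}$. This consists of the fiber over the center together with the two unit tangent vectors to the level curves of $f(x)f(y)$, so it is an open annulus. The page has no points over the interior of a negative face or of a side. Over a vertex we have $F=-\delta^2f'(x)f'(y)v_xv_y$, so the page contains two open arcs of that fiber. Its Euler characteristic is therefore $-2n$. It is connected and has $2n$ boundary components, so its genus is one.
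\end{proof}

\subsection{Pure braids}\label{curves}
We now place the curves of Section~\ref{factoring} on $S$, together with a unit vector field $v$ along their union. On the chain $c_1,\ldots,c_{2g}$ let $v=v_0=(1,1)/\sqrt2$, and orient each $c_j$ so that $\langle v_0,c_j'\rangle>0$.

The curves $a$ and $a'$ will be made of \dfn{bends}. A bend enters a face radially at the midpoint of a side, follows the circle $r=1/8$, and leaves radially at the midpoint of another side. Its two corners are rounded within $r<3/16$. Let $e_r$ be the outward radial unit vector, and let $e_\varphi$ be the angular unit vector in the direction of travel. Along the bend put
\[
v=\cos\zeta\,e_r+\sin\zeta\,e_\varphi .
\]
Here $\zeta=3\pi/4$ on the incoming part with $r\geq3/16$, and $\zeta=\pi/4$ on the outgoing part with $r\geq3/16$. In between, $\zeta'<0$, and $\zeta$ passes through $\pi/2$ on the circular part. Then $v$ has positive inner product with the velocity. Moreover, for $r\leq1/4$,
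\begin{equation}\label{bend}
W'=(r\cos\zeta)'=r'\cos\zeta-r\zeta'\sin\zeta>0 .
\end{equation}

Let $a$ be the union of two bends. The first, in $Q_{00}$, goes from $s_n$ to $s_4$ past $s_1,s_2,s_3$. The second, in $Q_{01}$, goes from $s_4$ to $s_n$ past $s_5,\ldots,s_{n-1}$. Their vector fields agree at both ends, and $v=v_0$ where $a$ crosses $c_4$. Let $a'$ be $\iota(a)$ with the opposite orientation and with the vector field $-\iota_*v$. This is again a union of two bends, and $v=v_0$ where $a'$ crosses $c_4$.

The curves $a$ and $a'$ cross $c_4$ and $c_n$ once each and miss the other $c_j$. Together they bound a regular neighborhood $S_1$ of $c_1\cup c_2\cup c_3$. Let $\CC=\{a,a',c_1,\ldots,c_{2g}\}$, and let $G$ be the union of these curves.

The complement of the chain is a disk, which $a$ and $a'$ cut into three disks. Each of the three contains an arc of $c_n$, because $c_n$ crosses both $a$ and $a'$.

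Let $Z$ be any finite subset of $c_n\setminus G$ containing no vertex. Choose small disjoint round disks $D_p$, centered at the points $p\in Z$, that miss $G$ and $c_{n-1}$. The fiber of $V$ over $p$ is Legendrian, and the preimage of $D_p$ is a standard neighborhood of it. The two transverse push-offs of this fiber are the tangent lifts of a small circle about $p$, traversed in the two directions. We denote the radius of these circles by $\epsilon_0$.

\begin{lemma}\label{braids}
If $\epsilon_0$ is small and $\delta$ is then chosen small, each of the following is a transverse knot and a pure braid with respect to $(B,\Theta)$:
\begin{enumerate}
\item the lift $(c,v)$ of a curve $c\in\CC$;
\item the tangent lift, in either direction, of the circle of radius $\epsilon_0$ about a point of $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
All of these lifts are transverse, since $\langle v,\gamma'\rangle>0$, and they miss $B$.

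In Item~(1), $\Theta$ is increasing by \eqref{mono} and \eqref{bend}. Along $c_j$, one factor of $F$ is constant and the other winds once around the origin. The lifts of $a$ and $a'$ each meet the page $\{\Theta=0\}$ once, at the zero of $W$ on the bend in a positive face.

In Item~(2), we may parametrize the circle so that $y=1+\epsilon_0\sin t$ and $v_y=\cos t$. As $f$ is linear near $1$, the factor $F_2$ is a positive multiple of $-\epsilon_0\sin t+i\delta\cos t$. It winds once, and for $\delta\leq\epsilon_0$,
\[
(\arg F_2)'=\frac{\epsilon_0\delta}{\epsilon_0^2\sin^2t+\delta^2\cos^2t}\geq\frac\delta{\epsilon_0}.
\]
Up to a constant, $\arg F_1=\arctan(\delta\ell(x)v_x)$. This has degree zero, and its derivative is at most $C\delta$ in absolute value, with $C$ independent of $\delta$ and of small $\epsilon_0$. So it suffices to take $\epsilon_0<1/C$.
\end{proof}

\subsection{Legendrian curves on a page}
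Let $J=\{6,10,14,\ldots,2g\}$. For $j\in J$ the curve $c_j$ lies over $y=-1$. Let $\Lambda_0\subset V$ be the Legendrian link consisting of these curves with the normal vector $(0,-1)$. This link meets the binding, so we have to move it.

\begin{lemma}\label{legendrian}
Let $T\subset V$ be a link each of whose components is either a circle as in Lemma~\ref{braids}(2), or a lift of a curve of $\CC$ by a vector field sufficiently close to $v$. Then $\Lambda_0$ is Legendrian isotopic, in the complement of $T$, to a link with the following property. It is a union of non-separating curves on one page of an open book that is the image of $(B,\Theta)$ under an isotopy fixed near $T\cup B$, and to which $\alpha_V$ is adapted.
\end{lemma}
\begin{proof}
For small $\epsilon>0$ and $j\in J$, let $e_j$ be the curve $y=-1+\epsilon f(x)$ in a flat collar of $c_j$. Give it the unit normal $\nu$ proportional to $(\epsilon f'(x),-1)$. These lifts form a Legendrian link $\Lambda_\epsilon$. Letting $\epsilon$ tend to $0$ gives a Legendrian isotopy to $\Lambda_0$. It avoids $T$, because $\nu$ is close to $(0,-1)$ while over these collars $T$ has direction close to $v_0$.

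We will slide $\Lambda_\epsilon$ to the page $P=\{\Theta=0\}$ along the geodesic flow. The curve $e_j$ passes through two vertices. At both of them $F=-\delta^2f'(x)f'(y)\nu_x\nu_y>0$, so those two points of $\Lambda_\epsilon$ are already in $P$. The rest of $e_j$ consists of an open arc in $Q_{00}$ and its image in $Q_{11}$ under $\iota$. The involution $\iota$ preserves $\Theta$ and reverses $\nu$. So it is enough to consider $Q_{00}$; in $Q_{11}$ everything is the same with the flow reversed.

At the point of $e_j$ with $x=x_0\in(-1,1)$, the function $W$ is a positive multiple of
\[
\frac{1-\epsilon^2f'(x_0)^2}{\epsilon f(x_0)}>0 .
\]
So $\Theta\in(0,\pi)$ there. Follow the geodesic backward until $W=0$. Along this geodesic $y$ increases, and $x$ moves away from $0$ if $x_0\neq0$, so that $\ell(x)\nu_x\leq0$. Also $\ell(y)\nu_y$ vanishes at $y=0$, and $W$ would tend to $-\infty$ if $|x|$ approached $1$. Thus the segment we have followed stays in the open half-square
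\[
H_j=\{|x|<1,\ -1<y<0\}\subset Q_{00}
\]
adjacent to $s_j$, unless it enters the disk $r\leq1/16$. In that case it stays in the disk, since $r$ decreases as long as $W>0$. In either case it ends on $P$. The time taken is a smooth function on $\Lambda_\epsilon$, including at the vertices, because the flow is transverse to $P$.

These flow segments avoid $T$. Indeed, in a positive face the curves $a$ and $a'$ stay in $r\geq1/8$ and only sweep from $s_n$ past $s_1,s_2,s_3$ to $s_4$, so they miss $H_j$. The disks $D_p$ and the curves $c_l$ also miss $H_j$ and the central disk.

The flow segments are also pairwise disjoint. If two of them met, they would lie on the same geodesic, end at the same point of $P$, and approach it from the same side. So one would contain the starting point of the other. But the half-squares $H_j$ are disjoint, and in $H_j$ a nearly vertical line meets $e_j$ only once.

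The geodesic flow is transverse to $\Lambda_\epsilon$, so the endpoints of the segments form an embedded link $\Lambda'\subset P$, and the segments have an embedded flow box neighborhood disjoint from $T\cup B$. There is an isotopy supported in this flow box that preserves each oriented flow line and carries $\Lambda'$ to $\Lambda_\epsilon$. The Reeb field is positively transverse to the pages of the image open book, so $\alpha_V$ is still adapted.

Finally, the angular momentum about the center of $Q_{00}$ is constant along geodesics. At the point of $e_j$ with $x=x_0$ it is a positive multiple of $x_0\nu_y-y\nu_x$, which has the sign of $-x_0$. The fiber over the center is a closed curve in $P$, and it separates the annulus $\{W=0\}$ according to this sign. So each component of $\Lambda'$ crosses that curve exactly once, and hence is non-separating.
\end{proof}

\section{Placing a Legendrian link on a genus one page}\label{proofs}

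We keep the notation of Section~\ref{unit}. Fix a point $b\in c_n\setminus G$ that is not a vertex and does not lie in $S_1$. Let $\Sigma$ be the complement in $S$ of a small open disk about $b$. Then $\CC$ is a system of curves on $\Sigma$ as in Section~\ref{factoring}.

\subsection{A holomorphic form}
Call the curves $c_j\in\CC$ with $j$ even \dfn{horizontal}, and the other curves of $\CC$ \dfn{vertical}. Curves of the same type are disjoint. At every crossing the horizontal curve points in the positive $x$-direction and the vertical curve in the positive $y$-direction. So we can apply Thurston's construction \cite{Thurston} in the following form.

Map a neighborhood of $G$ to the torus $\R^2/\Z^2$, with coordinates $(X_1,X_2)$, by an orientation-preserving local diffeomorphism. We require that each crossing go to the origin, and that each horizontal or vertical edge go once, positively, around the corresponding coordinate circle. The boundary of each of the three complementary disks then wraps a positive number of times around the complementary square. So the map extends to a branched covering of the torus with simple branch points. We may put these at any points of the three disks, and we put them on $c_n$, away from $b$ and the vertices.

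Pull back the complex structure, and let $\omega$ be the pullback of $e^{-i\pi/4}(dX_1+i\,dX_2)$. This is a holomorphic form on $S$ with simple zeros. Let $Z$ consist of $b$ and the zeros of $\omega$, and put
\[
\sigma_\theta=\re(e^{i\theta}\omega).
\]
For $0\leq\theta\leq\pi/8$, the form $\sigma_\theta$ is positive on every curve of $\CC$. The form $\sigma_{3\pi/4}=-dX_2$ vanishes on the horizontal curves. We write $\sigma$ for the $1$-form on $S\times S^1$ that vanishes on $\partial_\theta$ and restricts to $\sigma_\theta$ on $S\times\{\theta\}$. The map
\begin{equation}\label{ident}
(S\setminus Z)\times S^1\to V,\qquad(q,\theta)\mapsto\sigma_\theta(q)/|\sigma_\theta(q)|,
\end{equation}
is a contactomorphism from $\ker\sigma$ onto the part of $V$ over $S\setminus Z$. It identifies $\bigcup_{j\in J}c_j\times\{3\pi/4\}$ with $\Lambda_0$, and we use the same name for both links.

\subsection{Powers of the boundary twist}
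Near $b$ choose a coordinate $z=re^{i\varphi}$ with $\omega=dz$. For $k\geq2$, let $Y_k$ be obtained from $(S\setminus\{b\})\times S^1$ by attaching a solid torus with coordinates $(w,t)\in D^2\times S^1$ via
\begin{equation}\label{filling}
z=w^ke^{-it},\qquad\theta=\arg w .
\end{equation}
Its meridian has class $(k,1)$ in the $(\varphi,\theta)$ coordinates. So $\theta$ defines an open book on $Y_k$ with binding $\{w=0\}$, page $\Sigma$, and monodromy $\tau_\partial^k$. The supported contact structure is Stein fillable by the chain relation, and in particular it is tight. The following lemma is proven in Appendix~\ref{comp}.

\begin{lemma}\label{forms}
For all sufficiently large $k$ there are a $1$-form $\beta$ on $Y_k$ and a positive function $\rho$ on $S\setminus\{b\}$ with the following properties.
\begin{enumerate}
\item The form $\rho\sigma$ extends smoothly to $Y_k$, and $\beta+R\rho\sigma$ is a contact form for every $R\geq0$.
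\item The form $\beta$ is adapted. Off the binding it is $d\theta+\lambda_\theta$, where $\lambda_\theta$ is a family of $1$-forms on $S\setminus\{b\}$ that is independent of $\theta$ near $b$.
\item The form $\beta$ vanishes on $\Lambda_0$, and it is positive on $c\times\{\theta\}$ for $c\in\CC$ and $0\leq\theta\leq\pi/8$.
\end{enumerate}
\end{lemma}

Given curves $\gamma_1,\ldots,\gamma_N\in\CC$, with repetitions allowed, and distinct angles $\theta_1,\ldots,\theta_N\in(0,\pi/8)$, let
\begin{equation}\label{Tzero}
T_0=\bigcup_{l=1}^N\gamma_l\times\{\theta_l\}.
\end{equation}
This link is transverse for both $\beta$ and $\sigma$. We regard it as a link in $Y_k$ or, by \eqref{ident}, in $V$.

\begin{proposition}\label{transfer}
For large $k$, the triple $\big((Y_k,\ker\beta),T_0,\Lambda_0\big)$ is contactomorphic to the result of integral inadmissible surgery on $(V,T_0,\Lambda_0)$ along a link $T_Z$. This link consists of one transverse push-off of the fiber over each point of $Z$.
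\end{proposition}
\begin{proof}
Let $\chi$ be a function on $S$, with values in $[0,1]$, that equals $1$ near $Z$ and is supported in the interiors of the disks $D_p$. First deform $\beta$ to $\beta+R\rho\sigma$ with $R$ large. Then continue through the forms
\[
\big(1-s(1-\chi)\big)\beta+R\rho\sigma,\qquad0\leq s\leq1 .
\]
Where $\chi=1$, these are contact by Lemma~\ref{forms}. Over the compact support of $1-\chi$ they converge, after division by $R$, to the contact form $\rho\sigma$. So they are all contact if $R$ is large. Throughout the deformation $T_0$ is transverse and $\Lambda_0$ is Legendrian.

By Gray's theorem we may therefore assume that, over the complement of the disks $D_p$, the contact structure on $Y_k$ agrees with that of $V$ under \eqref{ident}. Over $D_p$, the manifold $V$ has a standard neighborhood of a Legendrian fiber, while $Y_k$ has a tight solid torus. Thus $Y_k$ is obtained from $V$ by contact surgery on these fibers.

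It remains to find the coefficients. We use coordinates $(\varphi,\theta)$, where $\varphi$ is the angle about $p$. The longitude given by nearby fibers is $\lambda=(0,1)$. The kernel of $\cos\theta\,dx-\sin\theta\,dy$ turns once clockwise as $\theta$ increases, so the contact framing is $\lambda-\mu$, where $\mu$ is the meridian in $V$.

At $b$ we have $\omega=dz$, so $\mu=(1,0)$. The meridian in $Y_k$ is $(k,1)=k\mu+\lambda$, so this is a contact $(k+1)$-surgery. At a zero of $\omega$ we may take $\omega=z\,dz$, so $\mu=(1,-1)$. The meridian in $Y_k$ is $(1,0)=\mu+\lambda$, so this is a contact $(2)$-surgery. The result now follows from Theorem~\ref{conway}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{giroux}, we may assume that $\Lambda$ lies on a page of an open book with connected binding and odd genus $g\geq3$, where $g$ is so large that $J$ has at least as many elements as $\Lambda$ has components. The complement of $\Lambda$ in the page is connected, and so is the complement of $\bigcup_{j\in J}c_j$ in $\Sigma$. By the classification of surfaces we can identify the page with $\Sigma$ so that $\Lambda$ becomes the union of some of the curves $c_j$ with $j\in J$. Discarding the unused components, we again write $\Lambda_0$ for the corresponding sublink. Let $\psi$ be the monodromy.

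Fix $\epsilon_0$ and $\delta$ as in Lemma~\ref{braids}. Choose $k$ large enough for Lemmas~\ref{factor} and~\ref{forms}, and write
\[
\psi=\tau_\partial^k\,\tau_{\gamma_1}^{-1}\cdots\tau_{\gamma_N}^{-1},\qquad\gamma_l\in\CC .
\]
Define $T_0$ by \eqref{Tzero}. We order the angles $\theta_l$ so that inserting $\tau_{\gamma_l}^{-1}$ at the angle $\theta_l$ in $Y_k$ gives the monodromy $\psi$. We also take all the $\theta_l$ very small; how small is specified in Step~2.

\smallskip
\noindent{\em Step 1: The pair $\big((Y,\xi),\Lambda\big)$ is obtained from $\big((Y_k,\ker\beta),\Lambda_0\big)$ by integral inadmissible surgery on $T_0$.}

Each $\gamma_l$ is non-separating. So there is a $1$-form $\lambda^{(l)}$ on $S\setminus\{b\}$ with $d\lambda^{(l)}>0$ that agrees with $\lambda_\theta$ near $b$ and equals $y\,dx$ on a thin annulus $\R/\Z\times(-2y_0,2y_0)$, in which $\gamma_l=\{y=y_0\}$ is oriented by $x$.

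Using convex combinations, change the family $\lambda_\theta$ near each angle $\theta_l$ so that it equals $\lambda^{(l)}$ in a neighborhood of $\theta_l$. By Lemma~\ref{adapted}(1) we obtain an adapted contact form $\beta'$ on $Y_k$. It vanishes on $\Lambda_0$ and equals $K\,d\theta+y\,dx$ near each of the annuli. The curves $\{y=0,\ \theta=\theta_l\}$ are Legendrian for $\beta'$, and $T_0$ is their positive transverse push-off.

By Section~\ref{twists}, contact $(+1)$-surgery on these Legendrian curves gives the open book $(\Sigma,\psi)$, together with an adapted contact form for which $\Lambda_0$ is Legendrian on the page $\theta=3\pi/4$. By Lemma~\ref{adapted}(2), this pair is contactomorphic to $\big((Y,\xi),\Lambda\big)$. By Theorem~\ref{conway}, the surgery is an integral inadmissible surgery on $T_0$. Finally, Lemma~\ref{adapted}(2) allows us to replace $\beta'$ by $\beta$ while preserving $T_0$ and $\Lambda_0$.

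\smallskip
\noindent{\em Step 2: The surgery link is a pure braid in $V$.}

By Step~1 and Proposition~\ref{transfer}, the pair $\big((Y,\xi),\Lambda\big)$ is obtained from $(V,\Lambda_0)$ by integral inadmissible surgery on $T_0\cup T_Z$. We may take the components of $T_Z$ to be circles as in Lemma~\ref{braids}(2).

Along $G$, consider the covector fields
\[
\eta_s=(1-s)\,\sigma_0+s\,\langle v,\cdot\,\rangle,\qquad0\leq s\leq1 .
\]
Each is positive on every curve of $\CC$, including on both branches at each crossing. The covector $\sigma_\theta$ is obtained by rotating $\sigma_0$ through the angle $\theta$, using the complex structure. Let $T_s$ be the link whose $l$th component is the lift of $\gamma_l$ by $\eta_s$ rotated in this way through $\theta_l$. For $s=0$ this is our link $T_0$.

The components of $T_s$ are disjoint because the $\theta_l$ are distinct. If the $\theta_l$ are small enough, the rotated covectors are still positive on all branches of $G$. So $T_s$ is a transverse isotopy. It misses $\Lambda_0$, whose covectors vanish on the curves $c_j$. It misses $T_Z$ because $G$ misses the disks $D_p$.

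The components of $T_1$ are $C^1$-close to the lifts in Lemma~\ref{braids}(1). So if the $\theta_l$ are small enough, $T=T_1\cup T_Z$ is a pure braid with respect to $(B,\Theta)$ and satisfies the hypothesis of Lemma~\ref{legendrian}. These bounds on the angles do not depend on $N$.

\smallskip
\noindent{\em Step 3: Conclusion.}

By Lemmas~\ref{openbook} and~\ref{legendrian}, after a Legendrian isotopy in the complement of $T$, the link $\Lambda_0$ is a union of non-separating curves on one page of a genus one open book for $V$, and $T$ is a pure braid for this open book. By Lemma~\ref{braid}, the surgery on $T$ only removes disks from the page and keeps $\Lambda_0$ on it. This does not change the genus, and the curves remain non-separating. Transporting this open book to $\big((Y,\xi),\Lambda\big)$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{surgerycor}]
Given a Legendrian link in $(Y_-,\xi_-)$, put it on a page using Theorem~\ref{main}. Legendrian surgery composes the monodromy with the right-handed twists about its components. Conversely, non-separating curves $\gamma_1,\ldots,\gamma_l$ can be Legendrian realized on distinct pages of $(P,\psi)$, and Legendrian surgery on the resulting link gives $(P,\psi\,\tau_{\gamma_1}\cdots\tau_{\gamma_l})$.
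\end{proof}

\begin{proof}[Proof of Corollary~\ref{knotcor}]
The upper bound is Theorem~\ref{main}. The lower bound is due to Onaran \cite{Onaran10}, and we recall the argument. If $L$ lay on a planar page, then Legendrian surgery on $L$ would be supported by a planar open book. The trace of this surgery is a Stein filling with intersection form $(\tb(L)-1)$, which is not negative definite. But every symplectic filling of a planar contact manifold is negative definite \cite{Etnyre04}.
\end{proof}

\appendix
\section{The family of contact forms}\label{comp}

\begin{proof}[Proof of Lemma~\ref{forms}]
We first make some choices that do not depend on $k$. Choose a $1$-form $\lambda^0$ on $S\setminus\{b\}$ with $d\lambda^0>0$ and $\lambda^0=(r^2-1)\,d\varphi$ near $b$. The curves $c_j$ with $j\in J$ are disjoint and their union is non-separating. So after adding a closed form that vanishes near $b$, we may assume that $\lambda^0$ restricts to zero on each of them.

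Let $\chi$ be a cutoff function that is supported in a small disk about $b$ and equals $1$ near $b$. Set
\[
\lambda^1_\theta=\lambda^0+C\Big(\sigma_\theta-d\big(\chi\re(e^{i\theta}z)\big)\Big).
\]
Then $d\lambda^1_\theta=d\lambda^0>0$, and $\lambda^1_{3\pi/4}$ vanishes on $c_j$ for $j\in J$. We fix $C$ so large that $\lambda^1_\theta$ is positive on all curves of $\CC$ for $0\leq\theta\leq\pi/8$.

Choose $r_0$ so that $\lambda^1_\theta=(r^2-1)\,d\varphi$ on the disk $r\leq2r_0$ about $b$. Choose a smooth function $u$ on $S\setminus\{b\}$ that equals $\log r-r^2/2$ on this disk. Let $S_0$ be the complement of the open disk $r<r_0$.

Now fix $k$. On $S_0$ define
\[
\lambda_\theta=\lambda^1_\theta/k\quad\text{and}\quad\rho=e^{u/k}.
\]
For $0<r\leq2r_0$ define $\lambda_\theta=h(r)\,d\varphi$, where $h'>0$, $h=(r^2-1)/k$ for $r\geq r_0$, and $h=(cr^{2/k}-1)/k$ near $0$ for some $c>0$. Extend $\rho$ as the solution of
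\begin{equation}\label{ode}
r\rho'=-h\rho ,
\end{equation}
which it already satisfies for $r_0\leq r\leq2r_0$. Put $\beta=d\theta+\lambda_\theta$. Item~(3) is then clear.

Near the binding, \eqref{filling} gives $r^{2/k}=|w|^2$ and $\varphi=k\theta-t$. Hence
\[
\beta=\frac1k(1-c|w|^2)\,dt+c|w|^2\,d\theta .
\]
This is a smooth contact form that is positive on the binding. Since $d\lambda_\theta>0$, Item~(2) follows.

By \eqref{ode}, $\rho$ is a constant multiple of $|w|e^{-c|w|^2/2}$ near the binding. So $\rho\sigma$ is a constant multiple of
\[
e^{-c|w|^2/2}\re\big(w\,d(w^ke^{-it})\big).
\]
This form is smooth, and it vanishes to order at least two along the binding. Thus $\alpha=\beta+R\rho\sigma$ satisfies the contact condition along the binding for every $R$.

Off the binding, write a dot for $\partial/\partial\theta$ and $d$ for the differential on $S$. We have $d\sigma_\theta=0$ and $-\sigma_\theta\wedge\dot\sigma_\theta=\frac i2\,\omega\wedge\overline\omega$. Therefore $\alpha\wedge d\alpha=d\theta\wedge\Omega$, where
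\[
\Omega=\big(d\lambda_\theta-\lambda_\theta\wedge\dot\lambda_\theta\big)+R\big(d\rho\wedge\sigma_\theta-\rho\,\lambda_\theta\wedge\dot\sigma_\theta-\rho\,\sigma_\theta\wedge\dot\lambda_\theta\big)+R^2\rho^2\,\tfrac i2\,\omega\wedge\overline\omega .
\]

For $0<r\leq r_0$ we have $\dot\lambda_\theta=0$ and
\[
\sigma_\theta=\cos(\theta+\varphi)\,dr-r\sin(\theta+\varphi)\,d\varphi .
\]
The coefficient of $R$ is then $-(r\rho'+h\rho)\sin(\theta+\varphi)\,dr\wedge d\varphi$, which vanishes by \eqref{ode}. The first term is positive and the last is non-negative, so $\Omega>0$.

On the compact surface $S_0$, measure forms with a fixed conformal metric, and write $\frac i2\omega\wedge\overline\omega$ as $|\omega|^2$ times its area form. The forms $\lambda_\theta$, $\dot\lambda_\theta$ and $d\rho/\rho$ are $1/k$ times forms that do not depend on $k$. So there are positive constants $C_1,C_2,C_3$, independent of $k$ and $R$, such that the density of $\Omega$ is at least
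\[
\frac{C_1}k-\frac{C_2}{k^2}-\frac{C_3}kR\rho|\omega|+R^2\rho^2|\omega|^2\ \geq\ \frac{C_1}k-\frac{C_2}{k^2}-\frac{C_3^2}{4k^2}.
\]
This is positive for large $k$, which proves Item~(1).
\end{proof}

\end{document}
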